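\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\bv}{b_{\mathrm{v}}}
\newcommand{\ram}{\mathfrak{r}}

\title[Birkhoff spectra of rational maps]{Birkhoff spectra and analyticity of the pressure for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the dimension spectrum of Birkhoff averages for an arbitrary rational map of degree at least two. On the conical Julia set we prove a conditional variational principle for all continuous potentials. For H\"older potentials, the spectrum is real analytic and is realized by a unique measure of positive entropy wherever a pressure gap holds. If the map is geometrically finite, the gap holds at every interior value outside the flat part. On the other hand, analyticity and the existence of the measure both fail for a polynomial whose Julia set contains a single, non-recurrent, critical point. Our main tool is a thermodynamic formalism that needs no hypothesis on the critical orbits. It shows in particular that the geometric pressure of every rational map is real analytic between the condensation and freezing points.
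\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a continuous map of a compact metric space and let $\phi$ be a continuous potential. An ergodic measure sees only one value of the Birkhoff average
\[
\lim_{n\to\infty}\frac1n\sum_{k=0}^{n-1}\phi(f^k(x)),
\]
but the points with another average may still form a set of positive Hausdorff dimension. Multifractal analysis asks how this dimension depends on the average. For conformal repellers and H\"older potentials, the dependence is real analytic and is described by a conditional variational principle \cite{BS}. Arima \cite{A1} recently obtained such a description for parabolic rational maps, which have no critical point in the Julia set. In this paper we allow arbitrary rational maps, and we show which parts of the description survive.

Let $f$ be a rational map of degree $d\geq2$ with Julia set $J$. Distances and derivatives are spherical. Let $M(f)$ be the set of invariant Borel probability measures on $J$. For $\mu\in M(f)$ we denote the entropy by $h(\mu)$ and put $\lambda(\mu):=\int\log|f'|\,d\mu$. Let $\E$ be the set of ergodic $\mu\in M(f)$ with $h(\mu)>0$. For $\mu\in\E$ we have $\dim_H(\mu)=h(\mu)/\lambda(\mu)$ by \cite{Ma}.

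A point $x\in J$ is \emph{conical} if there is $r>0$ such that, for infinitely many $n$, the map $f^n$ sends a neighborhood of $x$ conformally onto $B(f^n(x),r)$. The set $J_c$ of conical points satisfies (see \cite{DMNU,Mc,PU})
\begin{equation}\label{delta}
\delta:=\dim_H(J_c)=\sup\{h(\mu)/\lambda(\mu):\mu\in\E\}.
\end{equation}
The map $f$ is \emph{geometrically finite} if every critical point in $J$ has a finite orbit. In that case $J\setminus J_c$ is countable \cite[Section 6]{Mc}. Parabolic maps are geometrically finite.

For a continuous function $\phi:J\to\mathbb R$, let $B(\alpha)$ be the set of points of $J$ with Birkhoff average $\alpha$. We define
\[
b(\alpha):=\dim_H(B(\alpha)\cap J_c),\quad
I:=\overline{\Big\{\int\phi\,d\mu:\mu\in\E\Big\}},\quad
F:=\{\alpha\in I:b(\alpha)=\delta\}.
\]
Let $\alpha_{\min}$ and $\alpha_{\max}$ be the extreme values of $\int\phi\,d\mu$ on $M(f)$. For $(t,q)\in\mathbb R^2$ we put $\psi_{t,q}:=q\phi-t\log|f'|$ and
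\[
p(t,q):=\sup_{\mu\in\E}\Big(h(\mu)+\int\psi_{t,q}\,d\mu\Big),\quad
p_0(t,q):=\sup_{\mu\in\E}\int\psi_{t,q}\,d\mu,\quad
\N:=\{p>p_0\}.
\]
An interior point $\alpha$ of $I$ is \emph{regular} if there is $q$ with $(b(\alpha),q)\in\N$ and $p(b(\alpha),q)=q\alpha$. Our main theorem is the following.

\begin{thm}\label{main}
Let $f$ be any rational map of degree at least two and let $\phi:J\to\mathbb R$ be continuous.
\begin{itemize}
\item[(M1)] The set $I$ is an interval, and $B(\alpha)\cap J_c$ is at most countable for $\alpha\notin I$. For every $\alpha\in I$,
\begin{equation}\label{cvp}
b(\alpha)=\lim_{\epsilon\to0}\sup\Big\{\frac{h(\mu)}{\lambda(\mu)}:\mu\in\E,\ \Big|\int\phi\,d\mu-\alpha\Big|<\epsilon\Big\}.
\end{equation}
\item[(M2)] The set $F$ is a nonempty compact interval. The function $b$ is continuous on $I\setminus F$, strictly increasing on $[\min I,\min F]$ and strictly decreasing on $[\max F,\max I]$.
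\item[(M3)] Let $\phi$ be H\"older continuous. The regular values form an open set on which $b$ is real analytic. For each regular $\alpha$ there is exactly one $\mu_\alpha\in\E$ with $\int\phi\,d\mu_\alpha=\alpha$ and $\dim_H(\mu_\alpha)=b(\alpha)$.
\item[(M4)] Let $\phi$ be H\"older continuous and let $f$ be geometrically finite. Then $I=[\alpha_{\min},\alpha_{\max}]$, $b(\alpha)=\dim_H(B(\alpha))$, and every $\alpha\in(\alpha_{\min},\alpha_{\max})\setminus F$ is regular. For such $\alpha$, the measure $\mu_\alpha$ is the unique maximizer of $h(\mu)/\lambda(\mu)$ among all $\mu\in M(f)$ with $\lambda(\mu)>0$ and $\int\phi\,d\mu=\alpha$.
\end{itemize}
\end{thm}

The restriction to conical points cannot be removed from (M1), even for constant $\phi$, because $\delta<\dim_H(J)$ is possible \cite{AL}. One might hope that for every rational map the conclusions of (M3) hold on all of $\operatorname{Int}(I)\setminus F$. This is false, already for the mildest critical behavior that (M4) does not cover.

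\begin{thm}\label{example}
There are a quartic polynomial $f$ and a locally constant function $\phi$ on $J$ with the following properties. The Julia set contains exactly one critical point, this point is not recurrent, and $J\setminus J_c$ is countable. We have $F=\{\alpha_0\}$ with $\alpha_0<\max I=0$, and $b$ is not real analytic on $(\alpha_0,0)$. Moreover, if $\alpha<0$ is close to $0$, then no $\mu\in M(f)$ satisfies both $\int\phi\,d\mu=\alpha$ and $h(\mu)=b(\alpha)\lambda(\mu)$.
\end{thm}

The analytic part of Theorem \ref{main} rests on the next result.

\begin{thm}\label{thermo}
Let $f$ be any rational map of degree at least two and let $\phi$ be H\"older continuous. Then $p$ is real analytic on the open set $\N$. For $(t,q)\in\N$, the supremum defining $p(t,q)$ is attained by exactly one $\mu_{t,q}\in\E$, and
\[
\partial_tp(t,q)=-\lambda(\mu_{t,q}),\qquad \partial_qp(t,q)=\int\phi\,d\mu_{t,q}.
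\]
If $I$ is not a single point, then $\partial_q^2p>0$ on $\N$.
\end{thm}

Let $P(t):=\sup_{\mu\in M(f)}(h(\mu)-t\lambda(\mu))$ be the geometric pressure. The inequality $P(t)>\sup_{\mu\in M(f)}(-t\lambda(\mu))$ holds precisely on an interval $(t_-,t_+)\supset[0,\delta)$, whose ends are called the condensation and freezing points. Outside this interval $P$ is linear on each side \cite[Proposition 2.1]{PR}.

\begin{cor}\label{geometric}
For every rational map of degree at least two, $P$ is real analytic on $(t_-,t_+)$, and $-t\log|f'|$ has a unique equilibrium measure for each $t\in(t_-,t_+)$.
\end{cor}

We now compare these results with earlier work. Arima \cite[Theorem 1.1]{A1} proved the variational principle, analyticity, monotonicity and uniqueness on $(\alpha_{\min},\alpha_{\max})\setminus F$ for parabolic maps and potentials in a class $\mathcal H$. For parabolic maps our $F$ is the interval computed there, by \cite[Theorem 1.2 and Proposition 5.4]{A1}. The criterion given in \cite[Lemma 8.1]{A1} for membership in $\mathcal H$ requires a H\"older exponent above $k/(k+1)$ near the parabolic points, where $k$ is the largest number of petals. We allow critical points in $J$ and every H\"older exponent, and (M1) and (M2) need only continuity. The class $\mathcal H$ may also contain functions that are not H\"older continuous, and (M3) and (M4) say nothing about those. For smooth interval maps with critical points, a conditional variational principle and weak monotonicity were recently proved in \cite{A2}. The Lyapunov spectrum of general rational maps is studied in \cite{GPR}. As in these two papers, our proof of (M1) joins horseshoes by bridges.

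Corollary \ref{geometric} was proved by Makarov and Smirnov \cite{MS1} for $t<0$. Przytycki and Rivera-Letelier \cite{PR} proved it for maps that are expanding away from the critical points and have arbitrarily small nice couples. They noted that, for a general map, analyticity was unknown even near $t=0$. Dobbs \cite{D} proved uniqueness of equilibrium measures with positive exponent for all maps, and stated the expectation that they exist for $0<t<\delta$. To our knowledge, existence and analyticity for $t>0$ have remained open in general. When $\psi_{t,q}$ is itself H\"older continuous, as it is for parabolic maps, results of the type of Theorem \ref{thermo} are known; see \cite{DU,IR,SUZ,HT,A1}.

The key step is Proposition \ref{key}: all measures whose entropy exceeds a given positive number give definite mass to one set of backward orbits with large univalent branches. This is an analogue of a property of Hofbauer's tower \cite{H} and of strong positive recurrence \cite{BCS}. Its proof adapts the counting of bad pull-backs used in \cite{PR}. We then induce in the natural extension, following Dobbs \cite{D}, on nested sets in the sense of Pinheiro \cite{Pi}. Exponential tails follow from a variational argument, so no distortion estimate near the critical points is needed. The passage from the induced pressure to $p$, and from $p$ to $b$, follows \cite{SU,PR} and \cite{BS,A1}. The mechanism behind Theorem \ref{example} is the freezing phenomenon found for the geometric pressure in \cite{MS2,CR}.

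The paper is organized as follows. Section \ref{s2} constructs the induced systems, and Section \ref{s3} recalls facts about countable shifts. Section \ref{s4} proves Theorem \ref{thermo}. Section \ref{s5} studies the right-hand side of \eqref{cvp}, and Section \ref{s6} proves (M1)--(M3). Section \ref{s7} proves (M4), and Section \ref{s8} proves Theorem \ref{example}.

\textbf{Notations.} We write $\mu(\psi):=\int\psi\,d\mu$, and $S_n\psi$ for Birkhoff sums. The distance between $x$ and $y$ is $|x-y|$. We write $u\asymp v$ if $u/v$ is bounded above and below by positive constants. We put $L:=\max|f'|$, and $\PC$ is the union of the forward orbits of the critical values.

\section{Rational maps}\label{s2}
\subsection{Inverse branches}
A \emph{branch of order $n\geq0$} on a domain $W$ is a holomorphic map $g$ on $W$ with $f^n\circ g=\mathrm{id}$. Its image is a component of $f^{-n}(W)$. Thus two branches of the same order on $W$ are equal or have disjoint images.

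We use the spherical form of Koebe's theorem (see \cite{PU}). There are a small $r_0>0$ and $C_0\geq1$ such that, for $z\in J$, $r\leq r_0$ and every branch $g$ on $B(z,r)$,
\begin{gather}
\big|\log|g'(x)|-\log|g'(y)|\big|\leq C_0|x-y|/r\quad\text{for }x,y\in B(z,r/2),\label{K1}\\
g(B(z,r/2))\supset B(g(z),C_0^{-1}r|g'(z)|).\label{K2}
\end{gather}
All radii below are at most $r_0$, and we assume that no ball of radius $r_0$ contains $J$. Let $\kappa_r(n)$ be the supremum of $|g'(z)|$ over $z\in J$ and branches $g$ of order $n$ on $B(z,r)$. It is bounded in $n$ by \eqref{K2}, and
\begin{equation}\label{shrink}
\lim_{n\to\infty}\kappa_r(n)=0.
\end{equation}
Indeed, otherwise \eqref{K2} gives balls of a fixed radius, centered in $J$, whose images under arbitrarily high iterates do not cover $J$. This contradicts topological exactness.

Every $\mu\in M(f)$ satisfies $0\leq\lambda(\mu)\leq\log L$ by \cite{Pr}, and $h(\mu)\leq2\lambda(\mu)$ by Ruelle's inequality.

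\begin{lemma}\label{fiber}
Let $\mu\in M(f)$ be ergodic, and let $E_n\subset J$ be Borel sets such that $\limsup_n\mu(E_n)>0$. Then
\[
\limsup_{n\to\infty}\frac1n\log\max_{x\in J}\#(E_n\cap f^{-n}(x))\geq h(\mu).
\]
\end{lemma}
\begin{proof}
We may assume $h(\mu)>0$. Then $\mu$ has a one-sided generator of finite entropy, so Rokhlin's formula $h(\mu)=\mu(\log\mathrm{Jac})$ holds for the Jacobian $\mathrm{Jac}$ of $\mu$ (see \cite{Ma,PU,D}). Fix $\epsilon>0$ and let $E_n'$ be the set of $y\in E_n$ with $S_n\log\mathrm{Jac}(y)\geq n(h(\mu)-\epsilon)$. By Birkhoff's theorem, $\limsup_n\mu(E_n')>0$. The lemma follows from
\[
\mu(E_n')=\int\sum_{y\in E_n'\cap f^{-n}(x)}e^{-S_n\log\mathrm{Jac}(y)}\,d\mu(x).\qedhere
\]
\end{proof}

\subsection{Measures with large entropy}
Let $\hat J$ be the space of full orbits $\hat x=(x_n)_{n\in\mathbb Z}$ in $J$, with the shift $\hat f$. Let $\hat\mu$ denote the natural extension of $\mu\in M(f)$. Let $G_r^n$ be the set of $\hat x$ for which some branch of order $n$ on $B(x_0,r)$ sends $x_0$ to $x_{-n}$. These sets decrease with $n$, and we put $G_r:=\bigcap_nG_r^n$.

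\begin{prop}\label{key}
For every $h_0>0$ there are $r,\tau>0$ such that $\hat\mu(G_r)\geq\tau$ for all $\mu\in\E$ with $h(\mu)\geq h_0$.
\end{prop}
\begin{proof}
Take $\beta\in(0,1)$ with $\beta\log(2ed^2/\beta)<h_0$. Put $\tau:=\beta/2$ and fix an integer $N\geq4d/\beta$. Critical points in $J$ are not periodic. Hence there is $\eta>0$ such that, for every critical point $c$, no orbit in $J$ visits $B(c,\eta)$ at two distinct times that differ by at most $N$. Choose $r$ so that, for $j\leq N$, all components of the preimage under $f^j$ of a ball of radius $r$ have diameter less than $\eta$.

Suppose that $\mu\in\E$ and $\hat\mu(G_r)<\tau$. Then $\hat\mu(G_r^T)<\tau$ for some $T$. For $y\in J$ write $y_i:=f^i(y)$. Call $i\geq T$ \emph{good} if a branch of order $T$ on $B(y_i,r)$ sends $y_i$ to $y_{i-T}$. Let $E_n$ be the set of $y$ with at most $\tau n$ good indices in $[T,n]$. By Birkhoff's theorem, $\mu(E_n)\to1$.

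Fix $x\in J$. We describe $y\in E_n\cap f^{-n}(x)$ by descending from $i=n$ to $i=0$. If $i$ is good or $i<T$, we \emph{step} to $i-1$. There are at most $d$ choices for $y_{i-1}$. Otherwise, let $j\in[1,T]$ be the least integer such that no branch of order $j$ on $B:=B(y_i,r)$ sends $y_i$ to $y_{i-j}$, and \emph{jump} to $i-j$. Let $g$ be the branch of order $j-1$ on $B$ with $g(y_i)=y_{i-j+1}$. Since $g(B)$ is simply connected, the component $W$ of $f^{-1}(g(B))$ containing $y_{i-j}$ contains a critical point $c$. As $f(c)\in g(B)$, the branch $g$ is determined by $y_i$, $j$ and $c$. So, given $y_i$ and $j$, there are at most $d(2d-2)$ choices for $y_{i-j}$.

There are at most $\tau n+T$ steps, and at most $n/N$ jumps with $j>N$. If $j\leq N$, then $\operatorname{diam}W<\eta$ and $y_{i-j}\in B(c,\eta)$. Hence there are at most $(2d-2)(n/N+1)$ such jumps. For large $n$, the total number of moves is therefore at most $\beta n$. Choosing first the indices at which we stop and then the points, we get
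\[
\#(E_n\cap f^{-n}(x))\leq\sum_{m\leq\beta n}\binom nm(2d^2)^m\leq(2ed^2/\beta)^{\beta n}.
\]
Lemma \ref{fiber} gives $h(\mu)<h_0$.
\end{proof}

Given $\gamma>0$, a branch $g$ of order $n$ on a ball $B$ is \emph{hyperbolic} if
\[
\sup_B|(f^{n-j}\circ g)'|<e^{-\gamma j}\quad\text{for }1\leq j\leq n.
\]
In that case each $f^{n-j}\circ g$ is hyperbolic. If also $g(B)\subset B'$ and $g_1$ is hyperbolic on $B'$, then $g_1\circ g$ is hyperbolic on $B$. We call $\hat x$ \emph{hyperbolic on} $B\ni x_0$ if, for every $n$, a hyperbolic branch of order $n$ on $B$ sends $x_0$ to $x_{-n}$.

\begin{lemma}\label{pliss}
Given $r,\tau>0$, there are $R,\gamma,\tau'>0$ such that, whenever $\mu\in M(f)$ and $\hat\mu(G_r)\geq\tau$,
\[
\hat\mu(\{\hat x:\hat x\text{ is hyperbolic on }B(x_0,2R)\})\geq\tau'.
\]
\end{lemma}
\begin{proof}
Let $X$ be the set of $\hat x$ such that, for every $n\geq1$, at least $\tau n/2$ of the points $\hat x,\dots,\hat f^{-(n-1)}\hat x$ lie in $G_r$. Then $X\subset G_r$. The maximal ergodic theorem for $\tau/2-1_{G_r}$ gives $\hat\mu(G_r\setminus X)\leq\tau/2$, so $\hat\mu(X)\geq\tau/2$.

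Choose $N$ with $\kappa_r(n)\leq e^{-1}$ for $n\geq N$, and put $\gamma:=\tau/(8N)$. For $\hat x\in X$ let $s_n:=-\log|(f^n)'(x_{-n})|$. Cutting the backward orbit at every $N$th visit to $G_r$, we obtain $s_n\leq C-4\gamma n$, where $C>0$ depends only on $f$ and $r$. Since $s_0=0$, the sequence $s_n+2\gamma n$ attains its maximum at some $k\leq T:=C/(2\gamma)$. The point $\hat y:=\hat f^{-k}\hat x$ then satisfies $|(f^j)'(y_{-j})|^{-1}\leq e^{-2\gamma j}$ for all $j$. It lies in $G_{r'}$ with $r':=rL^{-T}$, because $f^k(B(y_0,r'))\subset B(x_0,r)$. If $R\leq r'/4$ and $2C_0R/r'<\gamma$, then $\hat y$ is hyperbolic on $B(y_0,2R)$ by \eqref{K1}. So we can take $\tau':=\tau/(2T+2)$.
\end{proof}

\subsection{Induced systems}
Fix $R$ and $\gamma$. For $z\in J$, let $\mathcal G(z)$ be the set of hyperbolic branches on $B(z,R)$, including the identity.

\begin{lemma}\label{nice}
Every $z\in J$ has a connected open neighborhood $U\subset B(z,R/4)$ with the following property. If $g\in\mathcal G(z)$ and $g(U)\cap U\neq\emptyset$, then $g(U)\subset U$ and $g(B(z,R))\subset B(z,R)$.
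\end{lemma}
\begin{proof}
Take $N$ with $e^{-\gamma N}\leq1/4$. Take $s\leq R/8$ such that $B(z,4s)$ contains no point of $f^{-m}(z)\setminus\{z\}$ for $m\leq N$. If $g\in\mathcal G(z)$ and $g(B(z,2s))$ meets $B(z,2s)$, then $|g(z)-z|<4s$. Hence
\begin{equation}\label{alt}
g(z)=z\quad\text{or}\quad\sup|g'|\leq1/4,
\end{equation}
and in both cases $g(B(z,R))\subset B(z,R)$.

Put $B:=B(z,s)$. Let $U_n$ be the component containing $B$ of the union of the sets $g(B)$, where $g\in\mathcal G(z)$ has order at most $n$. We show by induction that $U_n\subset B(z,2s)$; the case $n=0$ is clear. A point of $U_n\setminus B$ lies in a connected finite union $X$ of such sets $g(B)$, where $X$ meets $B$ and none of the sets is contained in $B$. Among these branches let $g$ have the least order $m\geq1$. The set $f^m(X)$ is connected, contains $B$, and is a union of images of $B$ under elements of $\mathcal G(z)$ of order less than $n$. Thus $f^m(X)\subset U_{n-1}\subset B(z,2s)$, and so $X\subset g(B(z,2s))$. Since $g(B)\not\subset B$, we have $g(z)\neq z$. By \eqref{alt}, $\operatorname{diam}X\leq s$. Hence $X\subset B(z,2s)$.

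Let $U:=\bigcup_nU_n$, and let $g\in\mathcal G(z)$ satisfy $g(U)\cap U\neq\emptyset$. The set $U$ is a union of sets $g_1(B)\subset B(z,2s)$, and for each of them $g\circ g_1\in\mathcal G(z)$. So $g(U)$ is a connected union of sets $g_2(B)$ with $g_2\in\mathcal G(z)$, and it meets $U$. Therefore $g(U)\subset U$.
\end{proof}

For $z$ and $U$ as in the lemma, we call
\[
Y:=\{\hat x\in\hat J:x_0\in U,\ \hat x\text{ is hyperbolic on }B(z,R)\}
\]
a \emph{base}. Let $\mathcal S$ be the semigroup of $g\in\mathcal G(z)$ of positive order with $g(U)\subset U$. Let $\A$ be the set of elements of $\mathcal S$ that are not compositions of two elements of $\mathcal S$. It generates $\mathcal S$. We denote the order of $a\in\A$ by $n_a$, and we identify a word $a_0\cdots a_k$ with $a_0\circ\dots\circ a_k$.

The sets $a(U)$, $a\in\A$, are pairwise disjoint. Indeed, suppose that $a(U)$ meets $a_1(U)$ and $n_a\leq n_{a_1}$. By Lemma \ref{nice}, $g:=f^{n_a}\circ a_1$ belongs to $\mathcal S\cup\{\mathrm{id}\}$. Since $a_1=a\circ g$, we get $g=\mathrm{id}$.

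Let $\hat x\in Y$. If $x_0\in a(U)$, then $\hat f^{n_a}\hat x\in Y$. Conversely, if $\hat f^n\hat x\in Y$ with $n\geq1$, then $x_0\in g(U)$ for some $g\in\mathcal S$ of order $n$, by Lemma \ref{nice}. Hence the \emph{first} return time of $\hat x$ to $Y$ is $n_a$, where $a$ is the unique letter with $x_0\in a(U)$.

Let $\sigma$ be the shift on $\Sigma:=\A^{\mathbb N\cup\{0\}}$. For $\mathbf a\in\Sigma$ and a function $\psi$ on $J$ we define
\[
\pi(\mathbf a):=\lim_{k\to\infty}a_0\circ\dots\circ a_k(z),\quad\rho(\mathbf a):=n_{a_0},\quad\tilde\psi(\mathbf a):=S_{\rho(\mathbf a)}\psi(\pi(\mathbf a)).
\]
A point of $Y$ that returns infinitely often in both directions is determined by its two-sided itinerary. So every $\mu\in\E$ with $\hat\mu(Y)>0$ induces an ergodic measure $\tilde\mu$ on $\Sigma$, which determines $\mu$. The formulas of Kac and Abramov give
\begin{equation}\label{kac}
\tilde\mu(\rho)=1/\hat\mu(Y),\quad h(\tilde\mu)=\tilde\mu(\rho)h(\mu),\quad\tilde\mu(\tilde\psi)=\tilde\mu(\rho)\mu(\psi)
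\end{equation}
for $\mu$-integrable $\psi$. We call $Y$ \emph{active} if such a $\mu$ exists. In that case $\#\A\geq2$. Moreover, some word $w_0$ satisfies $w_0(\overline U)\subset U$, namely any long initial word of an itinerary.

If $w_0$ occurs infinitely often in the future of a two-sided sequence, then $\pi$ maps all shifts of the sequence into $U$. So the sequence is the itinerary of a point of $Y$. Consequently:
\begin{equation}\label{project}
\begin{gathered}
\text{every ergodic $m$ on $\Sigma$ with $m(\rho)<\infty$, $h(m)>0$ and $m([w_0])>0$}\\
\text{equals $\tilde\mu$ for some $\mu\in\E$ with $\hat\mu(Y)>0$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{connect}
Let $Y$ and $Y_1$ be active bases with the same $R$ and $\gamma$. There is a word $w$ in the alphabet of $Y_1$ such that $\hat\mu(Y)\geq\hat\mu(Y_1)\tilde\mu_1([w])$ for all $\mu\in\E$ with $\hat\mu(Y_1)>0$. Here $\tilde\mu_1$ is the measure induced on $Y_1$.
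\end{lemma}
\begin{proof}
Let $z_1$ and $U_1$ be the data of $Y_1$. The words beginning with $w_0$ have infinitely many distinct fixed points in $U$, whereas $\PC$ contains only finitely many periodic points. So some $g\in\mathcal S$ has its fixed point $\zeta$ outside $\PC$. The preimages of $\zeta$ are dense in $J$, so there is a branch $u_0$ near $\zeta$ with $u_0(\zeta)\in U_1$. For large $k$, the branch $u:=u_0\circ g^k$ maps $B(z,R)$ into $U_1$. It is also hyperbolic for large $k$, because the inequality for $\sup|g'|$ is strict.

In the same way we find $u_1\in\mathcal G(z_1)$ that maps $B(z_1,R)$ into $U$. Then $w:=u\circ u_1$ lies in the semigroup of $Y_1$. If $\hat x\in Y_1$ and $x_0\in w(U_1)\subset u(U)$, then $\hat f^n\hat x\in Y$, where $n$ is the order of $u$. The inequality follows from the invariance of $\hat\mu$.
\end{proof}

\section{Thermodynamic formalism for the countable full shift}\label{s3}
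A function $\Psi$ on $\Sigma$ is \emph{locally H\"older} if there are $C>0$ and $\theta\in(0,1)$ such that it varies by at most $C\theta^k$ on every cylinder of length $k\geq1$. We denote its topological pressure by $\tilde P(\Psi)$. We use the following facts from \cite[Chapter 2 and Lemma 4.8.8]{MU}; see also \cite[Theorem 20.1.12]{URM}.
\begin{itemize}
\item[(T1)] We have $\tilde P(\Psi)=\log\sum_{a\in\A}\exp(\sup_{[a]}\Psi)+O(1)$. The pressure is the supremum of the pressures over finite subalphabets. It is also the supremum of $h(m)+m(\Psi)$ over the invariant $m$ for which $\Psi$ is integrable.
\item[(T2)] If $\tilde P(\Psi)<\infty$, there is a unique invariant Gibbs measure $m$. It satisfies $m([w])\asymp\exp(S_k\Psi-k\tilde P(\Psi))$ on $[w]$ for words $w$ of length $k$. It is ergodic, and it is the unique equilibrium measure if $\Psi$ is $m$-integrable.
\item[(T3)] On a finite-dimensional affine family of locally H\"older functions, $\tilde P$ is real analytic in the interior of the set where it is finite. There, its derivative in a direction $\Psi_1$ is $m(\Psi_1)$. Its second derivative in that direction is positive unless $\Psi_1-m(\Psi_1)=u-u\circ\sigma$ with $u$ bounded.
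\end{itemize}
The constants in (T1) and (T2) depend only on $C$ and $\theta$. If $\#\A\geq2$, the Gibbs property shows that each of two fixed letters follows any word with conditional probability bounded below. Hence there is $\vartheta<1$ with
\begin{equation}\label{decay}
m([w])\leq\vartheta^k\quad\text{for all words $w$ of length $k$.}
\end{equation}
In particular, $h(m)>0$.

\section{Thermodynamic formalism for rational maps}\label{s4}
In this section $\phi$ is H\"older continuous. When $(t,q)$ is fixed, we write $\psi:=\psi_{t,q}$, $p:=p(t,q)$ and $\F(\mu):=h(\mu)+\mu(\psi)$.

Let $Y$ be an active base. The functions induced by $\phi$ and by $\log|f'|$ are locally H\"older, by hyperbolicity and by \eqref{K1} respectively. Both are bounded in absolute value by a multiple of $\rho$. We put
\[
\tilde p(t,q,s):=\tilde P(\tilde\psi_{t,q}-s\rho).
\]

\begin{lemma}\label{nonpositive}
For every active base and every $(t,q)$ we have $\tilde p(t,q,p(t,q))\leq0$.
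\end{lemma}
\begin{proof}
Take a finite subalphabet that contains the letters of $w_0$ and has at least two elements. By \eqref{project}, its Gibbs measure equals $\tilde\mu$ for some $\mu\in\E$. By \eqref{kac}, its pressure is $\tilde\mu(\rho)(\F(\mu)-p)\leq0$. Now apply (T1).
\end{proof}

\begin{prop}\label{recurrent}
Given $r,\tau>0$, there are $\tau_1>0$ and a finite family $\mathcal Y$ of active bases with the following properties.
\begin{itemize}
\item[(i)] If $\mu\in\E$ and $\hat\mu(G_r)\geq\tau$, then $\hat\mu(Y_1)\geq\tau_1$ for some $Y_1\in\mathcal Y$.
\item[(ii)] For every $Y\in\mathcal Y$ and every $(t,q)$ there is $c>0$ such that all these $\mu$ satisfy $\hat\mu(Y)\geq c-(p-\F(\mu))$.
\end{itemize}
\end{prop}
\begin{proof}
Take $R,\gamma,\tau'$ from Lemma \ref{pliss}. Cover $J$ by finitely many, say $M$, of the sets $U$ from Lemma \ref{nice}. If $x_0\in U$ and $\hat x$ is hyperbolic on $B(x_0,2R)$, then $\hat x$ lies in the corresponding base. So (i) holds with $\tau_1:=\tau'/M$, where $\mathcal Y$ consists of the active ones among these bases.

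To prove (ii), let $Y_1\in\mathcal Y$ and let $w$ be the word from Lemma \ref{connect}. On the shift of $Y_1$ put $\Psi:=\tilde\psi-p\rho$. The function $s\mapsto\tilde P(\Psi-s1_{[w]})$ is strictly decreasing by (T2) and (T3). Hence $\eta:=-\tilde P(\Psi-1_{[w]})>0$ by Lemma \ref{nonpositive}. If $\hat\mu(Y_1)\geq\tau_1$, then (T1) and \eqref{kac} give
\[
-\eta\geq\frac{\F(\mu)-p}{\hat\mu(Y_1)}-\tilde\mu_1([w]).
\]
Thus $\hat\mu(Y)\geq\hat\mu(Y_1)\tilde\mu_1([w])\geq\eta\tau_1-(p-\F(\mu))$. We take for $c$ the least of the finitely many numbers $\eta\tau_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thermo}]
The numbers $\mu(\psi_{t,q})$ are Lipschitz in $(t,q)$, uniformly in $\mu$. So $p$ and $p_0$ are Lipschitz, and $\N$ is open.

Fix $(t,q)\in\N$ and $0<h_0\leq(p-p_0)/2$. Take $r,\tau$ from Proposition \ref{key}, then any $Y\in\mathcal Y$ and $c\leq h_0$ from Proposition \ref{recurrent}. If $\mu\in\E$ and $\F(\mu)>p-c/2$, then $h(\mu)\geq\F(\mu)-p_0\geq h_0$. Therefore
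\begin{equation}\label{spr}
\mu\in\E,\ \F(\mu)>p-c/2\quad\Longrightarrow\quad\hat\mu(Y)\geq c/2.
\end{equation}

We first estimate the finite sums $Z_n:=\sum_{n_a=n}\exp(\sup_{[a]}\tilde\psi)$. Suppose $Z_n>0$, and fix two letters $a_1,a_2$. Concatenate independently chosen words $w_0a_ia$ with $i\in\{1,2\}$ and $n_a=n$, where $w_0a_ia$ has probability $\exp(\sup_{[a]}\tilde\psi)/(2Z_n)$. These words have a common length $\ell$, independent of $n$. Averaging over $\ell$ shifts gives an ergodic measure $m$ with $h(m)>0$, $m([w_0])>0$ and
\[
\ell\,m(\rho)=n+O(1),\qquad\ell\,(h(m)+m(\tilde\psi))=\log Z_n+O(1).
\]
By \eqref{project}, $m=\tilde\mu$ for some $\mu\in\E$. For large $n$ we have $\hat\mu(Y)=1/m(\rho)<c/2$. So $\F(\mu)\leq p-c/2$ by \eqref{spr}, and \eqref{kac} yields
\[
\log Z_n\leq n(p-c/2)+O(1).
\]
By (T1) and (T3), $\tilde p$ is finite and real analytic near $(t,q,p(t,q))$.

Let $(t',q')$ be close to $(t,q)$. By the uniform Lipschitz property and \eqref{spr}, every $\mu\in\E$ that nearly attains $p(t',q')$ satisfies $\hat\mu(Y)\geq c/2$. Applying (T1) and \eqref{kac} to a maximizing sequence, we get $\tilde p(t',q',p(t',q'))\geq0$. With Lemma \ref{nonpositive}, this gives
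\begin{equation}\label{zero}
\tilde p(t',q',p(t',q'))=0.
\end{equation}
Let $m$ now be the Gibbs measure of $\tilde\psi-p\rho$. Since $\partial_s\tilde p=-m(\rho)\in(-\infty,0)$, the implicit function theorem shows that $p$ is real analytic at $(t,q)$.

By \eqref{decay} and \eqref{project}, $m$ is induced by some $\mu_{t,q}\in\E$. By (T2), \eqref{kac} and \eqref{zero}, $\F(\mu_{t,q})=p$. Any $\mu\in\E$ with $\F(\mu)=p$ charges $Y$ by \eqref{spr}. Then $\tilde\mu$ is an equilibrium measure, so $\tilde\mu=m$ and $\mu=\mu_{t,q}$. Differentiating \eqref{zero} gives the formulas for the first derivatives.

Finally, suppose that $I$ is not a point. Put $\alpha:=\mu_{t,q}(\phi)$ and take $\nu\in\E$ with $\nu(\phi)\neq\alpha$. In the argument above we may take $h_0\leq h(\nu)$ and choose $Y$ with $\hat\nu(Y)>0$. The function $\Psi_1:=\tilde\phi-\alpha\rho$ satisfies $m(\Psi_1)=0\neq\tilde\nu(\Psi_1)$, so it is not the coboundary of a bounded function. Differentiating \eqref{zero} twice shows that $m(\rho)\,\partial_q^2p$ is the second derivative of $\tilde P$ in the direction $\Psi_1$. This is positive by (T3).
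\end{proof}

\begin{proof}[Proof of Corollary \ref{geometric}]
For $t\in(t_-,t_+)$, every ergodic measure that nearly attains $P(t)$ has positive entropy. By ergodic decomposition, $P(t)=p(t,0)>p_0(t,0)$, and almost every ergodic component of an equilibrium measure is an equilibrium measure in $\E$. Apply Theorem \ref{thermo}.
\end{proof}

\section{Variational Birkhoff spectrum}\label{s5}
Here $\phi$ is only continuous. Let $\bv(\alpha)$ denote the right-hand side of \eqref{cvp}, and define the compact sets
\[
K:=\overline{\{(\mu(\phi),\lambda(\mu),h(\mu)):\mu\in\E\}}\subset\mathbb R^3,\qquad I_0:=\{a:(a,0,0)\in K\}.
\]
Then $I$ is the first projection of $K$. Moreover, $p(t,q)$ and $p_0(t,q)$ are the maxima of $h+qa-tl$ and $qa-tl$ over $(a,l,h)\in K$.

Fix a repelling periodic point $\xi\notin\PC$. Choose $D:=B(\xi,r_1)$ so small that the branch fixing $\xi$ is a contraction on a neighborhood of the closure of $2D:=B(\xi,2r_1)$. A \emph{block of order $n$} is a nonempty set $\W$ of branches $g$ of order $n$ on $2D$ with $g(2D)\subset D$ and $|g'|\leq1/2$ on $D$. It has \emph{type $(a,l,h)$ up to $\epsilon$} if, for all $g\in\W$ and $x\in D\cap J$,
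\[
\Big|\frac{S_n\phi(g(x))}n-a\Big|\leq\epsilon,\quad\Big|\frac{\log|g'(x)|}n+l\Big|\leq\epsilon,\quad\Big|\frac{\log\#\W}n-h\Big|\leq\epsilon.
\]
The set $\W\W_1$ of compositions of two blocks is a block with $\#\W\cdot\#\W_1$ elements.

A ball $V$ is \emph{admissible} if some branch on a neighborhood of $\overline V$ takes values in $D$. Since backward orbits are dense in $J$, countably many admissible balls cover $J\setminus\PC$.

\begin{lemma}\label{closing}
Let $V$ be admissible, $z\in J$ and $r\leq r_0$. There are branches $g_{\rm in}$ and $g_{\rm out}$, of total order $n_0$, with the following property. Let $n$ be large, and let $\mathcal C$ be a nonempty set of branches $g$ of order $n$ on $B(z,r)$ with $g(B(z,r/2))\cap V\neq\emptyset$. Then the maps $g^*:=g_{\rm out}\circ g\circ g_{\rm in}$, $g\in\mathcal C$, form a block with $\#\mathcal C$ elements. Uniformly on $D\cap J$ and in $x\in B(z,r/2)\cap J$,
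\[
\log|(g^*)'|=\log|g'(z)|+O(1),\qquad S_{n+n_0}\phi\circ g^*=S_n\phi(g(x))+o(n).
\]
\end{lemma}
\begin{proof}
Let $g_{\rm out}$ be a branch witnessing that $V$ is admissible. Take a branch near $\xi$ that sends $\xi$ into $B(z,r/2)$, and precompose it with a high power of the contraction fixing $\xi$. This gives $g_{\rm in}:2D\to B(z,r/2)$. By \eqref{K1} and \eqref{shrink}, the diameter of $f^{n-j}(g(B(z,r/2)))$ tends to $0$ as $j\to\infty$, uniformly in $g$. All assertions follow from this, \eqref{K1} and the uniform continuity of $\phi$.
\end{proof}

\begin{lemma}\label{blocks}
\begin{itemize}
\item[(i)] Let $\mu\in M(f)$ be ergodic, with $\mu(\PC)=0$ and $\hat\mu(G_r)>0$ for some $r$. For every $\epsilon>0$ there is a block of type $(\mu(\phi),\lambda(\mu),h(\mu))$ up to $\epsilon$. This applies to every $\mu\in\E$.
\item[(ii)] If a block has type $k$ up to $\epsilon$, then $k$ is within distance $\epsilon$ of $K$ in the maximum norm.
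\item[(iii)] The set $K$ is convex.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Choose $z\in J$ with $\hat\mu(G_r\cap\{x_0\in B(z,r/4)\})>0$, and an admissible $V$ with $\mu(V)>0$. Let $E_n$ be the set of $y\in V\cap J$ with the following properties: $y\in g(B(z,r/4))$ for a branch $g$ of order $n$ on $B(z,r/2)$, and the averages of $\phi$ and $\log|f'|$ over the first $n$ iterates of $y$ are within $\epsilon/2$ of their integrals. By ergodicity, $\limsup_n\mu(E_n)>0$. For infinitely many $n$, Lemma \ref{fiber} lets us select exactly $\lceil e^{n(h(\mu)-\epsilon/2)}\rceil$ such branches. Now apply Lemma \ref{closing}. Measures in $\E$ satisfy the hypotheses by Proposition \ref{key} and because they have no atoms.

(ii) Let $\W$ be the block and $n$ its order. If $\#\W\geq2$, then $f^n$ on the limit set of $\W$ is conjugate to a full shift. The uniform Bernoulli measure, averaged over $n$ iterates of $f$, belongs to $\E$ and has entropy $n^{-1}\log\#\W$. Its triple is within $\epsilon$ of $k$. If $\#\W=1$, we apply this to $\W^j\W_0$ and let $j\to\infty$. Here $\W_0$ is a block with at least two elements, which exists by (i).

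(iii) Apply (i) to two measures in $\E$, and (ii) to the blocks $\W^i\W_1^j$ for suitable $i$ and $j$.
\end{proof}

\begin{prop}\label{variational}
We have $\bv=\delta$ on $I_0$. For $\alpha\in I\setminus I_0$,
\begin{equation}\label{slice}
\bv(\alpha)=\max\{h/l:(\alpha,l,h)\in K\}.
\end{equation}
Moreover, (M2) holds with $\bv$ in place of $b$.
\end{prop}
\begin{proof}
By \eqref{delta}, $0\leq h\leq\delta l$ on $K$. Clearly $\bv(a)\geq h/l$ if $(a,l,h)\in K$ and $l>0$, and $\bv$ is upper semicontinuous. For $\alpha\notin I_0$, the coordinate $l$ is bounded away from $0$ on the part of $K$ where $a$ is near $\alpha$. This gives \eqref{slice}. For $\alpha\in I_0$, the ratio $h/l$ is constant on the segment from $(\alpha,0,0)$ to the triple of any $\mu\in\E$. This gives $\bv(\alpha)=\delta$.

It follows that $\{\bv=\delta\}$ is the projection of the nonempty compact convex set $K\cap\{h=\delta l\}$. So it is a compact interval $[\alpha_-,\alpha_+]$. Joining a maximizer in \eqref{slice} to points of $K$ above the ends of $I$ shows that $\bv$ is lower semicontinuous on $I\setminus I_0$.

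Let $\alpha_+<\alpha_1<\alpha_2\leq\max I$ and put $t:=\bv(\alpha_2)<\delta$. The set $K$ contains a point with $a=\alpha_2$ and $h=tl$. Since $\bv(\alpha_+)>t$, it also contains a point with $a<\alpha_1$ and $h>tl$. The segment between them contains a point with $a=\alpha_1$ and $h>tl$. Hence $\bv(\alpha_1)>\bv(\alpha_2)$. The other side is symmetric.
\end{proof}

\section{Conditional variational principle}\label{s6}
\begin{prop}\label{upper}
If $\alpha\notin I$, then $B(\alpha)\cap J_c\subset\PC$. If $\alpha\in I$, then $b(\alpha)\leq\bv(\alpha)$.
\end{prop}
\begin{proof}
For $\alpha\in I_0$ we have $b(\alpha)\leq\delta=\bv(\alpha)$. So let $\alpha\notin I_0$. The set $B(\alpha)\cap J_c\setminus\PC$ is covered by countably many sets $X$ of the following form. For an admissible $V$, a point $z\in J$ and $r\leq r_0$, the set $X$ consists of the $x\in B(\alpha)\cap V$ that lie in $g(B(z,r/2))$ for branches $g$ on $B(z,r)$ of arbitrarily large order.

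Fix $\epsilon>0$. Let $\mathcal C_{n,j}$ be the set of branches $g$ of order $n$ on $B(z,r)$ such that $\lfloor-\log|g'(z)|\rfloor=j$ and $g(B(z,r/2))$ contains a point $x\in V\cap J$ with $|S_n\phi(x)/n-\alpha|<\epsilon$. For large $n$, only $0\leq j\leq n\log L$ can occur. If $n$ is large and $\mathcal C_{n,j}\neq\emptyset$, Lemmas \ref{closing} and \ref{blocks}(ii) show that
\[
(\alpha,\ j/n,\ n^{-1}\log\#\mathcal C_{n,j})
\]
is within $2\epsilon$ of $K$. If $\alpha\notin I$, this is impossible for small $\epsilon$, and so $X=\emptyset$.

Let $\alpha\in I\setminus I_0$ and $t>\bv(\alpha)$. By \eqref{slice}, $h-tl<0$ on $K\cap\{a=\alpha\}$. By compactness there are $\epsilon,\eta>0$ such that $\#\mathcal C_{n,j}\leq e^{tj-\eta n}$ for all large $n$. Hence
\[
\sum_n\sum_j\sum_{g\in\mathcal C_{n,j}}(\operatorname{diam}g(B(z,r/2)))^t<\infty.
\]
Every point of $X$ lies in infinitely many of these sets, so $\dim_H(X)\leq t$.
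\end{proof}

\begin{prop}\label{lower}
For $\alpha\in I$ we have $b(\alpha)\geq\bv(\alpha)$.
\end{prop}
\begin{proof}
Let $0<t<\bv(\alpha)$. By Lemma \ref{blocks}(i), there are blocks $\W_k$ of orders $n_k$ such that, for $g\in\W_k$,
\[
|S_{n_k}\phi\circ g/n_k-\alpha|\leq1/k\quad\text{and}\quad|g'|^t\geq1/\#\W_k\quad\text{on }D\cap J.
\]
Form a sequence of blocks $\mathcal V_1,\mathcal V_2,\dots$ by repeating $\W_k$ exactly $kn_{k+1}$ times, for $k=1,2,\dots$. The order of $\mathcal V_j$ is then $o(j)$. Let $X$ be the set of points $\lim_jg_1\circ\dots\circ g_j(\xi)$ with $g_j\in\mathcal V_j$. Let $m$ be the image on $X$ of the product of the uniform distributions. By construction, $X\subset B(\alpha)$.

Let $x\in X$. Write $x=g(y)$ with $g=g_1\circ\dots\circ g_j$ and $y\in D\cap J$, and put $\varrho_j:=|g'(y)|$. The branch $g$ is defined on $B(y,r_1)$ for every $j$, so $x\in J_c$. By \eqref{K2}, the ball $B(x,C_0^{-1}r_1\varrho_j)$ lies in $g(2D)$. This set is disjoint from the images of the other compositions of length $j$. Hence
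\[
m(B(x,C_0^{-1}r_1\varrho_j))\leq\prod_{i\leq j}(\#\mathcal V_i)^{-1}\leq\varrho_j^t.
\]
Since $\varrho_j\leq2^{-j}$ and $\varrho_j\geq\varrho_{j+1}\geq L^{-o(j)}\varrho_j$, we have $\log\varrho_{j+1}/\log\varrho_j\to1$. So the lower local dimension of $m$ is at least $t$ at every point of $X$, and $\dim_H(X)\geq t$.
\end{proof}

\begin{proof}[Proof of (M1)--(M3)]
Lemma \ref{blocks}(iii) and Propositions \ref{variational}, \ref{upper} and \ref{lower} give (M1) and (M2).

Let $\phi$ be H\"older continuous and let $\alpha$ be regular. Put $t:=b(\alpha)$ and take $q$ as in the definition of regularity. By Proposition \ref{variational}, $K$ contains a point $(\alpha,l,tl)$. So $p(t,q')\geq q'\alpha$ for all $q'$, with equality at $q$. Thus
\begin{equation}\label{system}
p(t,q)=q\alpha,\qquad\partial_qp(t,q)=\alpha.
\end{equation}
By Theorem \ref{thermo}, $\mu_\alpha:=\mu_{t,q}$ satisfies $\mu_\alpha(\phi)=\alpha$ and $h(\mu_\alpha)=t\lambda(\mu_\alpha)$. Any $\mu\in\E$ with these two properties attains $p(t,q)$, and so equals $\mu_\alpha$.

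The Jacobian determinant of the system \eqref{system} with respect to $(t,q)$ is $-\lambda(\mu_\alpha)\,\partial_q^2p\neq0$. So for $\alpha'$ near $\alpha$ there is a solution $(t',q')\in\N$ that depends analytically on $\alpha'$. The measure $\mu_{t',q'}$ shows that $b(\alpha')\geq t'$. Since $p_0(t',q')<q'\alpha'$, we have $\alpha'\notin I_0$. Since $p(t',q')=q'\alpha'$, we have $h\leq t'l$ on $K\cap\{a=\alpha'\}$. By \eqref{slice}, $b(\alpha')=t'$. Hence $\alpha'$ is regular and $b$ is analytic near $\alpha$.
\end{proof}

\section{Geometrically finite maps}\label{s7}
In this section $\phi$ is H\"older continuous, and we use the notation of Section \ref{s4}. The first lemma holds for every rational map.

\begin{lemma}\label{escape}
If $\mu_n\in\E$ and $\mu_n(\psi)\to p$, then $\hat\mu_n(G_r)\to0$ for every $r$.
\end{lemma}
\begin{proof}
Otherwise, by Proposition \ref{recurrent}(i), there is an active base $Y$ such that $\hat\mu_n(Y)$ is bounded away from $0$ along a subsequence. Put $\Psi:=\tilde\psi-p\rho$. By \eqref{kac}, $\tilde\mu_n(\Psi)\to0$ along this subsequence. On the other hand, Lemma \ref{nonpositive}, (T2) and \eqref{decay} give $S_k\Psi\leq k\log\vartheta+O(1)$ on $\Sigma$. Hence $\tilde\mu_n(\Psi)\leq\log\vartheta<0$, a contradiction.
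\end{proof}

Now let $f$ be geometrically finite. Then $\mathcal P:=\overline{\PC}\cap J$ is finite and forward invariant, and its cycles are repelling or parabolic (see \cite[Section 6]{Mc}). If the distance from $x_0$ to $\overline{\PC}$ is at least $r$, then $\hat x\in G_r$.

For $y\in J$, let $\ram(y)$ be the largest local degree of an iterate $f^m$, $m\geq0$, at a point of $f^{-m}(y)$. It is finite, because an orbit in $J$ meets each critical point at most once. It exceeds $1$ exactly on $\PC\cap J$, and
\begin{equation}\label{ram}
\ram(f(y))\geq\ram(y)\deg_yf.
\end{equation}
In particular, $\ram$ is constant on every cycle $O\subset\mathcal P$. Let $\mu_O$ be the invariant measure on $O$, and put
\[
l_O:=\lambda(\mu_O)/\ram(O),\qquad s_O:=q\mu_O(\phi)-tl_O.
\]

\begin{lemma}\label{cycle}
For every cycle $O\subset\mathcal P$ we have $(\mu_O(\phi),l_O,0)\in K$. If $O$ is repelling, then $p>s_O$.
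\end{lemma}
\begin{proof}
Take $y\in O$ and $x\in f^{-m}(y)$ with $\deg_xf^m=\ram(O)$. By maximality, $x\notin\PC$. Let $\ell$ be a period of $y$, chosen so that the multiplier is $1$ in the parabolic case. Let $u$ be the local inverse of $f^\ell$ that fixes $y$. Choose a ball $B:=B(z,r)$ with $z\in J$ and $\overline B\cap\overline{\PC}=\emptyset$ on which $u^j\to y$ uniformly. In the parabolic case we take it in a repelling petal. For large $j$ there is a branch $g_j$ on $B$ with $f^m\circ g_j=u^j$, such that $g_j\to x$. It satisfies
\[
|g_j'(z)|\asymp|(u^j)'(z)|\,|u^j(z)-y|^{1/\ram(O)-1}.
\]
In the parabolic case, $|(u^j)'(z)|$ and $|u^j(z)-y|$ decay polynomially, so $\log|g_j'(z)|=o(j)$. In the repelling case, both are comparable to $e^{-j\ell\lambda(\mu_O)}$, so $|g_j'(z)|\asymp e^{-j\ell l_O}$. Lemmas \ref{closing} and \ref{blocks}(ii), applied to the single branches $g_j$, give the first assertion.

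Let $O$ be repelling. Since $\phi$ is H\"older continuous, the Birkhoff sum of $\psi$ along $g_j^*$ is $j\ell s_O+O(1)$ on $D\cap J$. Fix a large $j_0$ such that $u^j(B)\cap B=\emptyset$ for $j\geq j_0$. For $i\geq3$, consider the branches
\[
g^*_{jj_0}\circ g^*_{(i-j)j_0},\qquad1\leq j<i.
\]
They have a common order $n$, and the sum of $\psi$ along each is $ns_O+O(1)$, uniformly in $i$. They are distinct: for $j<j'$, the iterate that carries the image of the $j$th branch into $B$ carries the image of the $j'$th into $u^{(j'-j)j_0}(B)$. The Bernoulli measure of this block therefore gives
\[
p\geq s_O+\frac{\log(i-1)-O(1)}n.
\]
This exceeds $s_O$ for large $i$.
\end{proof}

\begin{lemma}\label{lsc}
If $\mu_n\in\E$ converge weakly to a convex combination $\sum_O\beta_O\mu_O$, then $\liminf_n\lambda(\mu_n)\geq\sum_O\beta_Ol_O$.
\end{lemma}
\begin{proof}
Put
\[
u(x):=\sum_{y\in\mathcal P}\Big(\frac1{\ram(y)}-1\Big)\log|x-y|,\qquad\varphi:=\log|f'|+u\circ f-u.
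\]
Near any $y\in J$, the function $\varphi$ differs by a continuous function from
\[
\Big(\frac{\deg_yf}{\ram(f(y))}-\frac1{\ram(y)}\Big)\log|x-y|.
\]
The coefficient is nonpositive by \eqref{ram}. So $\varphi$ extends to a lower semicontinuous function $J\to(-\infty,\infty]$. At a point $y$ of a cycle $O$, its value is $\ram(O)^{-1}\log|f'(y)|$ plus terms that cancel around the cycle. Hence $\mu_O(\varphi)=l_O$.

For $\mu\in\E$, the function $u$ is finite almost everywhere, and the coboundary $u\circ f-u=\varphi-\log|f'|$ is bounded below. By Birkhoff's theorem and recurrence, its integral is $0$. So $\mu(\varphi)=\lambda(\mu)$, and the lemma follows from lower semicontinuity.
\end{proof}

\begin{proof}[Proof of (M4)]
Since $J\setminus J_c$ is countable, $b(\alpha)=\dim_H(B(\alpha))$. For every ergodic $\mu\in M(f)$ with $h(\mu)=0$, there is $l\leq\lambda(\mu)$ with $(\mu(\phi),l,0)\in K$. This follows from Lemma \ref{cycle} if $\mu(\mathcal P)>0$, and from Lemma \ref{blocks}(i) and (ii) otherwise. Hence $I=[\alpha_{\min},\alpha_{\max}]$, and
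\begin{equation}\label{zeroentropy}
\mu(\psi_{t,q})\leq p_0(t,q)\quad\text{for all such $\mu$ and all $t\geq0$.}
\end{equation}

Let $\alpha\in\operatorname{Int}(I)\setminus F$ and $t:=b(\alpha)\in[0,\delta)$. The concave function
\[
a\mapsto\max\{h-tl:(a,l,h)\in K\}
\]
vanishes at $\alpha$ by \eqref{slice}. If $-q$ is the slope of a supporting line at $\alpha$, then $p(t,q)=q\alpha$. Since $p(t,0)>0$, we have $q\neq0$.

Suppose that $(t,q)\notin\N$. Then there are $\mu_n\in\E$ with $\mu_n(\psi)\to p$, and we may assume that they converge weakly. By Lemma \ref{escape}, the limit is supported on $\mathcal P$, so it has the form $\sum_O\beta_O\mu_O$. Lemma \ref{lsc} gives $p\leq\sum_O\beta_Os_O$. By Lemma \ref{cycle}, $s_O\leq p$, with strict inequality for repelling cycles. Hence $q\alpha=p=q\mu_O(\phi)$ for some parabolic cycle $O$. Then $\alpha=\mu_O(\phi)\in I_0\subset F$, a contradiction. So $\alpha$ is regular.

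Finally, let $\mu\in M(f)$ satisfy $\mu(\phi)=\alpha$ and $h(\mu)\geq t\lambda(\mu)$. Then $\F(\mu)\geq p$. By \eqref{zeroentropy} and Theorem \ref{thermo}, every ergodic measure other than $\mu_\alpha$ has $\F<p$. By ergodic decomposition, $\mu=\mu_\alpha$.
\end{proof}

\section{Proof of Theorem \ref{example}}\label{s8}
In this section we use the Euclidean metric, which does not change Lyapunov exponents or dimensions.

\subsection{The map}
For $|v|\leq3$ and a large constant $A$, let
\[
f(z):=Az^2(z-1)(z+2)+v,\qquad\Delta:=B(0,10).
\]
The set $f^{-1}(\Delta)$ contains $J$ and has three components $U_0\ni0$, $U_1\ni1$ and $U_2\ni-2$, of diameter $O(A^{-1/2})$. The map $f:U_0\to\Delta$ has degree two, with critical point $0$ and critical value $v$. The other critical values lie outside $\Delta$ and escape. For $i=1,2$, the map $f:U_i\to\Delta$ has an inverse $g_i$, and
\[
|g_1'|=\frac{1+O(1/A)}{3A},\qquad|g_2'|=\frac{1+O(1/A)}{12A}.
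\]
The Lipschitz constant of $\log|g_i'|$ is $O(1/A)$. For a word $w$ in $\{1,2\}$, let $g_w$ be the corresponding composition, $|w|$ the length of $w$, and $N(w)$ the number of $2$'s in $w$. The maps $g_w$ have uniformly bounded distortion. Let $\Lambda\subset J$ be their limit set.

Define $\omega\in\{1,2\}^{\mathbb N}$ by $\omega_k=2$ if and only if $k$ is a square, and put $\omega|k:=\omega_1\cdots\omega_k$. The point of $\Lambda$ with itinerary $\omega$ depends continuously on $v$ and has modulus at most $3$. By Brouwer's theorem we can choose $v$ equal to this point. We now fix $A$ and $v$. The critical point $0$ lies in $J$ and is not recurrent. A point of $J$ either visits $U_0$ infinitely often or lands in $\Lambda$, so it is conical unless it is an iterated preimage of $0$.

Let $\phi:=0$ on $J\cap U_1$ and $\phi:=-1$ on $J\setminus U_1$. Let $e^{2\chi}$ be the modulus of the multiplier of the fixed point in $U_1$. A run of $j$ letters $1$ contributes $e^{-2\chi j+O(1/A)}$ to $|g_w'|$. A letter $2$ contributes $e^{-2\chi}(1/4+O(1/A))$. Hence
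\begin{equation}\label{gw}
C^{-1}5^{-N(w)}\leq e^{2\chi|w|}|g_w'|\leq C\quad\text{on }\Delta.
\end{equation}

\subsection{The first return map}
The ball $B(0,1/2)$ is disjoint from $\PC$. The first return map to $J\cap U_0$ is a full shift. Its letters are the branches $a=g_0^\pm\circ g_w$ on $B(0,1/2)$, where $g_0^\pm$ are the two local inverses of $f|_{U_0}$. On $[a]$ we have $\rho=1+|w|$ and $\tilde\phi=-1-N(w)$. On $U:=B(0,1/4)$ the letters satisfy $|a'|\leq1/2$ and \eqref{K1}-type distortion bounds, so Section \ref{s3} applies. Every ergodic measure on $J$ either is carried by $\Lambda$ or induces a measure on this shift, with \eqref{kac}. Conversely, ergodic measures on the shift with integrable $\rho$ arise in this way.

Write $w=(\omega|k)w'$ with $k\geq0$ maximal. For $x\in U$, the distance between $g_{w'}(x)$ and $f^k(v)$ is comparable to $1$. By Koebe's theorem, $|g_w(x)-v|\asymp|g_{\omega|k}'|$. Since $|(g_0^\pm)'(y)|\asymp|y-v|^{-1/2}$, we get
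\begin{equation}\label{letter}
|a'|\asymp|g_{\omega|k}'|^{1/2}|g_{w'}'|\quad\text{on }U.
\end{equation}
Take $w'$ empty and let $k\to\infty$. Then \eqref{gw}, \eqref{letter} and Lemmas \ref{closing} and \ref{blocks}(ii) give
\begin{equation}\label{ghost}
(0,\chi,0)\in K.
\end{equation}
Also $|a'|\leq\min\{1/2,Ce^{-\chi\rho}\}$, and $\Lambda$ is expanding. So $\lambda$ is bounded away from $0$ on $\E$. Hence $I_0=\emptyset$ and $(\delta,0)\in\N$. Every $\alpha\in F$ satisfies $p(\delta,q)\geq q\alpha$ for all $q$, and $p(\delta,0)=0$. Therefore $F=\{\alpha_0\}$, where
\[
\alpha_0:=\partial_qp(\delta,0)=\mu_{\delta,0}(\phi)<0=\max I.
\]

For $0<t<3$ and $q>0$, put $G(t,q):=\tilde P(\tilde\psi_{t,q}+t\chi\rho)$ and
\[
y(w):=e^{-qN(w)+t\chi|w|}|g_w'(0)|^t,\qquad\Gamma(t,q):=\sum_wy(w).
\]
By \eqref{letter}, on $[a]$ we have $\exp(\tilde\psi_{t,q}+t\chi\rho)\asymp e^{-q}x_k\,y(w')$, where
\[
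x_k:=e^{-q\lfloor\sqrt k\rfloor}\big(e^{2\chi k}|g'_{\omega|k}(0)|\big)^{t/2}\leq Ce^{-q\lfloor\sqrt k\rfloor}.
\]
We have $x_0=1$, and every word $w'$ that starts with $1$ occurs with $k=0$. Moreover $y(w_1w_2)\asymp y(w_1)y(w_2)$, so $\sum_w(1+|w|)y(w)\leq C\Gamma^2$. It follows that
\begin{equation}\label{sums}
e^{G}\asymp e^{-q}\Gamma,\qquad\sum_a\sup_{[a]}\big(\rho\,e^{\tilde\psi_{t,q}+t\chi\rho}\big)\leq Ce^{-q}\Gamma^2.
\end{equation}
The constants are uniform when $q$ is bounded away from $0$.

Let $p_\Lambda(t,q)$ be the pressure of $\psi_{t,q}$ on $\Lambda$. The words of length $n$ contribute to $\Gamma$ an amount comparable to $e^{n(p_\Lambda+t\chi)}$. Hence $G$ is finite exactly on the open set where $p_\Lambda<-t\chi$. It is real analytic there by (T3), and it tends to $\infty$ as $p_\Lambda+t\chi\uparrow0$ with $q$ bounded away from $0$ and $\infty$. If $G(t,q)\leq0$, then every ergodic measure has $\F\leq-t\chi$, and so $p(t,q)\leq-t\chi$.

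\subsection{The phase transition}
Fix $t\in(0,\delta]$. We have $\partial_qG\leq-1$ where $G$ is finite, and $\Gamma$ is finite for large $q$ by \eqref{gw}. For small $q>0$ we have $G(t,q)>0$, because $p(t,0)\geq0$. So $G(t,\cdot)$ has a unique zero $q(t)>0$, which is real analytic in $t$.

Let $m_t$ be the Gibbs measure at $(t,q(t))$. By \eqref{sums}, $m_t(\rho)<\infty$, so $m_t$ is induced by some $\mu_t\in\E$. By (T2) and the inequality $p_\Lambda<-t\chi$,
\begin{equation}\label{only}
p(t,q(t))=-t\chi,\text{ and $\mu_t$ is the only $\mu\in M(f)$ with }\F(\mu)\geq-t\chi.
\end{equation}
Put $\alpha(t):=-t\chi/q(t)$. Then $p(t,q(t))=q(t)\alpha(t)$. By \eqref{slice},
\begin{equation}\label{below}
b(\alpha(t))\leq t\quad\text{whenever }\alpha(t)\in I.
\end{equation}

Now let $t\to0$. Since $p(0,0)>0$, the number $q(t)$ stays bounded away from $0$. By \eqref{sums}, $\Gamma:=\Gamma(t,q(t))\asymp e^{q(t)}$. The words without $2$'s give $\Gamma\geq c/t$. If $e^{-q(t)}\leq t\chi/2$, then \eqref{gw} gives
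\[
\Gamma\leq C\sum_n\big(e^{-t\chi}(1+t\chi/2)\big)^n\leq C'/t.
\]
Otherwise $\Gamma\asymp e^{q(t)}\leq2/(t\chi)$. Thus $e^{q(t)}\asymp\Gamma\asymp1/t$ in all cases, and $\alpha(t)=o(t)$. By \eqref{sums} and the Gibbs property, $m_t(\rho)\leq C/t$. Since $\tilde\phi\leq-1$, for small $t$ we obtain
\[
\mu_t(\phi)\leq-1/m_t(\rho)\leq-t/C<\alpha(t)<0.
\]
The triple of $\mu_t$ and the point \eqref{ghost} both lie in the plane $h+q(t)a-tl=-t\chi$. The segment between them contains a point of $K$ with $a=\alpha(t)$, and at this point $h=tl$. Together with \eqref{below}, this gives
\begin{equation}\label{frozen}
b(\alpha(t))=t\quad\text{for all small }t>0.
\end{equation}
A measure $\mu\in M(f)$ with $\mu(\phi)=\alpha(t)$ and $h(\mu)=t\lambda(\mu)$ would have $\F(\mu)=-t\chi$. By \eqref{only} it would equal $\mu_t$, but $\mu_t(\phi)\neq\alpha(t)$. As $t\to0$, the values $\alpha(t)$ cover a left neighborhood of $0$. This proves the last assertion of the theorem.

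It remains to prove that $b$ is not analytic. By \eqref{below}, $\alpha(t)\neq\alpha_0$ for $t<\delta$. By continuity, $\alpha(t)\in(\alpha_0,0)$ for all $t\in(0,\delta)$. Suppose that $b$ is real analytic on $(\alpha_0,0)$. Then \eqref{frozen} extends to all $t\in(0,\delta)$. By upper semicontinuity, $b(\alpha(\delta))=\delta$, that is, $\alpha(\delta)=\alpha_0$. So the convex function $q\mapsto p(\delta,q)$ meets its tangent line $q\mapsto q\alpha_0$ both at $0$ and at $q(\delta)>0$. It is therefore affine between these points. This contradicts $\partial_q^2p(\delta,0)>0$, which holds by Theorem \ref{thermo}. \qed

\end{document}
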